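\documentclass[leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainlemm}{Lemma}
\renewcommand{\themainlemm}{\Alph{mainlemm}}
\swapnumbers
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}
\newtheorem{obsv}[subsubsection]{Observation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\ori}{\mathrm{or}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}

\title{The integral homology of unordered configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
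We determine the integral cohomology groups of the unordered configuration spaces
of any manifold of finite type, for any number of points.
At each prime, the answer is the homology of an explicit algebra with divided powers.
This algebra is a tensor product of two factors.
One is built from the cup product of the manifold,
and refines the known rational model.
The other is generated by Moore complexes and depends only on Betti numbers.

In particular, we compute the homology of configuration spaces
of even dimensional manifolds modulo odd primes,
which is the case not covered by the theorem of B\"odigheimer, Cohen and Taylor.
For closed orientable manifolds, the result depends only on the cohomology ring.
Steenrod operations and Massey products play no role.
\end{abstract}

\maketitle

\section*{Introduction}

Let $B_k(M)$ be the space of $k$-element subsets of an $n$-manifold $M$.
For $M=\RR^n$, these spaces assemble to the free $E_n$-algebra on one generator,
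whose homology is classical~\cite{Arnold,Cohen}.
For a general manifold, two situations are understood.
With coefficients in $\FF_2$, or in any field when $n$ is odd,
the homology of $B_k(M)$ depends only on $n$ and on the Betti numbers of~$M$
(B\"odigheimer--Cohen--Taylor~\cite{BCT}, see also L\"offler--Milgram~\cite{LM}).
With rational coefficients and $n$ even,
it is computed by a small complex whose differential is the cup product
(F\'elix--Thomas~\cite{FT}, Knudsen~\cite{Knudsen}).
As far as we know, there has been no general answer for $n$ even in odd characteristic,
and hence none over the integers.

\medskip
We give such an answer here.
Suppose that $n$ is even.
Let $Y$ be a minimal model of the Borel--Moore chains of $M$ over $\ZZ_{(p)}$,
and let $V$ be the analogous complex with coefficients in the orientation system.
The dual of the cup product gives a morphism $\Gamma(Y)\rightarrow\Gamma(V)$
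between the free algebras with divided powers on these complexes.
We prove that
\begin{equation}\label{eqn:Intro}
\bigoplus_k H^{nk-*}(B_k(M);\ZZ_{(p)})
\cong H_*\Bigl(\bigl(\Gamma(V)\Lot_{\Gamma(Y)}\ZZ_{(p)}\bigr)\otimes\Gamma(U)\Bigr),
\end{equation}
where $U$ is an explicit sum of Moore complexes.
We also write down generators and differentials for the derived tensor product.

\medskip
The rational theory reflects the formality of $E_n$-operads.
Formality fails over the integers, but Koszul duality persists, by a theorem of Fresse~\cite{Fresse}.
The global form of this duality~\cite{AF}
exchanges configuration spaces with the factorization homology of the trivial algebra $\ZZ[x]/(x^2)$.
We only need an elementary geometric version of this exchange.
Its advantage is that $\ZZ[x]/(x^2)$ is strictly commutative and has a single relation.
The problem thus becomes the computation of a derived quotient
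of one free simplicial commutative ring by another.

The homotopy of a free simplicial ring contains, besides divided powers,
the infinite families of generators found by Cartan~\cite{Cartan}.
These could support differentials of any length.
Our main observation is that they split off at the chain level,
because the relation $x^2$ becomes a sum of products on the homology of~$M$.

\medskip
Several special cases have been obtained before.
Napolitano~\cite{Napolitano} made integral computations for a few points on surfaces.
Brantner--Hahn--Knudsen~\cite{BHK}, Chen--Zhang~\cite{CZ} and Zhang~\cite{Zhang}
used spectral Lie algebras to treat small numbers of points modulo~$p$.
Bianchi and Stavrou~\cite{BS} settled the case of orientable surfaces with one boundary component
by homological algebra over a divided power algebra.
The first factor of~(\ref{eqn:Intro}) generalizes their description.

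We also borrow several ideas.
The presentation of compactified configuration spaces by one generator and one relation
is due to Randal-Williams~\cite{RW}, who deduced the rational model from it.
Kallel~\cite{Kallel} had used Tor groups over the homology of symmetric products
to study spaces of divisors on curves.
The models of~\S\ref{Interlude} are Cartan's,
and the use of such models to prove collapse theorems
is familiar from two-stage Postnikov systems~\cite{GM}.

Our theorem is additive: it does not give the cup product of $B_k(M)$.
As in characteristic zero, the groups of a particular manifold
have to be extracted from the model by linear algebra.

\subsection*{Contents}
The prologue defines the model and states the theorems.
In~\S\ref{FirstStep}, we express the cochains of configuration spaces as a derived quotient.
The interlude~\S\ref{Interlude} rebuilds Cartan's models in the weight graded form that we need.
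In~\S\ref{SecondStep}, we show that the higher operations vanish on sums of products.
In~\S\ref{FinalStep}, we turn this vanishing into a splitting.
The epilogue treats surface braid groups and spaces of maps to spheres.

\subsection*{Conventions and background}
We fix a prime $p$, possibly $p=2$, and we put $R=\ZZ_{(p)}$.
Our complexes are non-negatively graded complexes of free $R$-modules.
They carry a second grading, the weight, which all maps preserve and which creates no signs.
They have finite rank in each weight and degree.
We write $|c|$ for the degree of an element and $\wt(c)$ for its weight.
The suspension $C[1]$ is spanned by elements $\sigma c$ with $d\sigma c=-\sigma dc$.
A complex is \emph{minimal} if $dC\subset pC$.

We write $N$ for the normalization of simplicial modules, $K$ for its inverse,
and
\begin{equation*}
S(C)=N\Sym(KC).
\end{equation*}
This is a graded commutative dg-algebra under the shuffle product.
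Derived tensor products are formed with the bar construction.
We use three standard results.
\begin{itemize}
\item[(D)]
Chain homotopic maps correspond under $K$ to simplicially homotopic maps,
and the functors $\Sym^k$ preserve simplicial homotopies~\cite{Dold}.
\item[(Q)]
Let $A\rightarrow B$ be a degreewise flat map of torsion free simplicial commutative $R$-algebras,
with $A$ augmented.
Then $NB\Lot_{NA}R\rightarrow N(B\otimes_A R)$ is a quasi-isomorphism.
(Apply the Eilenberg--Zilber theorem to the bar construction; compare~\cite[II.6]{Quillen}.)
\item[(I)]
There is a quasi-isomorphism $N\Lambda^k(KC)[k]\simeq N\Sym^k(K(C[1]))$~\cite[I.4.3.2]{Illusie}.
\end{itemize}

\section*{Prologue: the model and the main theorems}

\subsection{Algebras with divided powers}

\subsubsection{Free divided algebras}
We call a torsion free graded commutative dg-algebra \emph{divided}
if $z^r$ is divisible by $r!$ whenever $z$ has positive even degree.
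We then put $\gamma_r(z)=z^r/r!$.

Let $C$ be a complex in positive weights, with a homogeneous basis.
Let $\Gamma(C)$ be the tensor product of
the polynomial algebras on the basis elements of degree $0$,
the exterior algebras on those of odd degree,
and the algebras $\bigoplus_r R\gamma_r(c)$ on those of positive even degree.
This algebra is divided.
Every chain map from $C$ to a divided algebra extends uniquely to $\Gamma(C)$.

\subsubsection{Moore complexes}
Let $P(e,w)$ be the complex of weight $w$ with generators $u$ of degree $e$ and $v$ of degree $e+1$,
and with $dv=pu$.
For any complex $C$ in positive weights, we put
\begin{equation*}
C^{\sharp}=\bigoplus_{c}\bigoplus_{i\geq 1}P\bigl(p^i|c|+1,\,p^i\wt(c)\bigr),
\end{equation*}
where $c$ runs over the basis elements of positive even degree.
We place $R[d]$ in weight $1$ and define
\begin{equation}\label{eqn:Recursion}
T_0=0,\qquad T_{d+1}=T_d[1]\oplus(R[d]\oplus T_d)^{\sharp}.
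\end{equation}
Thus $T_1=T_2=0$ and $T_3=\bigoplus_{i\geq 1}P(2p^i+1,p^i)$.
If $C$ is bounded, minimal and concentrated in one weight $w$, we put
\begin{equation*}
C^{+}=\bigoplus_d T_d^{\oplus\rk C_d},\quad\text{with all weights multiplied by $w$.}
\end{equation*}

\subsubsection{Killing a chain map}\label{Prologue:Killing}
Let $f:C\rightarrow A$ be a chain map from a minimal complex in positive weights to a divided algebra.
We form an algebra $A\langle C;f\rangle$
by tensoring $A$ with the free divided algebra on the following generators.
\begin{itemize}
\item
Each basis element $c$ gives a generator $\sigma c$, of degree $|c|+1$ and weight $\wt(c)$.
\item
If $|c|$ is positive and even, then $c$ also gives generators $u_{c,i}$ and $v_{c,i}$ for $i\geq 1$,
of degrees $p^i|c|+1$ and $p^i|c|+2$, and of weight $p^i\wt(c)$.
\end{itemize}
We write $u_{c,0}=\sigma c$ and $c'=f(c)-\sigma dc$.
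The differential is
\begin{equation}\label{eqn:Differential}
d\sigma c=c',\qquad
du_{c,i}=\gamma_{p^i}(c'),\qquad
dv_{c,i}=\gamma_{p^{i-1}}(c')^{p-1}u_{c,i-1}-\nu_i\,u_{c,i},
\end{equation}
where $\nu_i=(p^i)!/((p^{i-1})!)^p$.
We have $d^2=0$ because $\gamma_{p^{i-1}}(z)^p=\nu_i\gamma_{p^i}(z)$.
Note that $\nu_i$ is $p$ times a unit of $R$.

\subsection{The data attached to a manifold}

\subsubsection{The diagonal}
Let $M$ be a connected topological manifold of dimension $n\geq 1$
which is the interior of a compact manifold $\bar{M}$.
The boundary of $\bar{M}$ may be empty, and $M$ need not be orientable.
Let $R^{\ori}$ be the orientation system.
We choose minimal complexes
\begin{equation*}
V\simeq C^{BM}_*(M;R^{\ori}),\qquad Y\simeq C^{BM}_*(M;R)
\end{equation*}
equivalent to the Borel--Moore chains.
We place $V$ in weight $1$ and $Y$ in weight~$2$.
Let $\Delta:Y\rightarrow V\otimes V$ be a chain map
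dual, up to homotopy, to the cup product of compactly supported cochains.
We denote its composite with the multiplication by
\begin{equation*}
q:Y\xrightarrow{\Delta}V\otimes V\rightarrow\Gamma(V).
\end{equation*}

\subsubsection{The class of a point}\label{Prologue:Point}
Since $H_0(Y)$ is free, the complex $Y$ splits as $Y_0\oplus Y_{>0}$.
If $V_0\not=0$, then $M$ is closed,
and we can write $V_0=Rt$ and $Y_0=Ry_0$ with $q(y_0)=t^2$.
In this case, we put $Y'=Y_{>0}$,
and we let $\bar{\Gamma}(V)$ and $\bar{S}(V)$ be the quotients of $\Gamma(V)$ and $S(V)$ by $t^2$.
If $V_0=0$, we put $Y'=Y$, $\bar{\Gamma}(V)=\Gamma(V)$ and $\bar{S}(V)=S(V)$.
As $t^2$ is not a zero divisor, we have in both cases a quasi-isomorphism
\begin{equation}\label{eqn:Point}
\Gamma(V)\langle Y;q\rangle\xrightarrow{\sim}\bar{\Gamma}(V)\langle Y';q\rangle.
\end{equation}

\subsection{The main theorems}
Let $R(m)$ be the $m$th tensor power of the sign local system on $B_k(M)$.
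Constant coefficients are the case $m=0$.
A subscript $k$ denotes the component of weight $k$.

\begin{mainthm}\label{Thm:Model}
The following holds for all $k$ and $j$.
\begin{enumerate}
\item
If $n+m$ is even, then
\begin{equation*}
H^j(B_k(M);R(m))\cong H_{nk-j}\bigl(\Gamma(V)\langle Y;q\rangle\otimes\Gamma(U)\bigr)_k,
\end{equation*}
where $U=V^+\oplus Y^+[1]\oplus(Y^+)^{\sharp}$.
\item
If $n+m$ is odd, then
\begin{equation*}
H^j(B_k(M);R(m))\cong H_{(n+1)k-j}\bigl(\Gamma(V[1]\oplus(V[1])^+)\bigr)_k.
\end{equation*}
\end{enumerate}
Both isomorphisms come from isomorphisms in the derived category of $R$,
and therefore hold with coefficients in any $R$-module.
\end{mainthm}

The integral homology groups of $B_k(M)$ are finitely generated,
so the theorem determines them when $p$ runs over all primes.
The second assertion is an integral form of the theorem of~\cite{BCT}.
The substance of the paper is in the first assertion, which has the following consequences.

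\begin{mainthm}\label{Thm:Consequences}
Fix an even dimension $n$.
\begin{enumerate}
\item
The groups $H_*(B_k(M);\FF_p)$ depend only on the cup product
\begin{equation*}
H^*_c(M;\FF_p^{\ori})\otimes H^*_c(M;\FF_p^{\ori})\rightarrow H^*_c(M;\FF_p).
\end{equation*}
\item
If $M$ is closed and orientable with torsion free homology,
then the groups $H_*(B_k(M);\ZZ)$ depend only on the ring $H^*(M;\ZZ)$.
\item
The series $\sum_{j,k}\dim H^j(B_k(M);\FF_p)\,s^{nk-j}w^k$
is a rational function times an infinite product which depends only on the ranks of $V$ and $Y$,
namely the Poincar\'e series of the graded module $\Gamma(V)\langle Y;q\rangle\otimes\Gamma(U)$.
\end{enumerate}
\end{mainthm}

\begin{proof}
The differentials of $V$ and $Y$ vanish modulo $p$,
and they vanish outright in the situation of (2).
The map $\Delta$ is then determined by the cup product in cohomology.
This gives (1) and (2).

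For (3), we work modulo $p$ with the right-hand side of~(\ref{eqn:Point}).
Let $E$ be the subalgebra of $\bar{\Gamma}(V)/p$ generated by $V$.
It is finite dimensional, and it is a tensor factor.
If $a,b$ are basis elements of $V$ whose product has positive even degree,
then $\gamma_r(ab)$ lies in $E$ for $r<p$ and vanishes for $r\geq p$.
Hence all the elements $q(y)$ and $\gamma_r(q(y))$ lie in $E$,
and almost all of them vanish for reasons of weight.

Our complex is therefore the tensor product of a factor with zero differential
and a complex $E\otimes\Lambda\otimes\Gamma$,
where $\Lambda$ has finitely many odd generators and $\Gamma$ has finitely many even generators.
These even generators do not occur on the right-hand sides of~(\ref{eqn:Differential}) modulo $p$,
so the differential commutes with the partial derivatives with respect to them.
The dual of $E\otimes\Lambda\otimes\Gamma$ is thus a finitely generated dg-module over a polynomial ring.
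This module and its homology both have rational Poincar\'e series.
\end{proof}

The proof of Theorem~\ref{Thm:Model} occupies \S\S\ref{FirstStep}--\ref{FinalStep}.

\section{First step: duality and the derived quotient}\label{FirstStep}

The composite of $\Delta$ with the shuffle product is a chain map $Y\rightarrow S(V)$,
which we still call $q$.
It induces a map of simplicial algebras $\Sym(KY)\rightarrow\Sym(KV)$.
This section establishes:

\begin{mainlemm}\label{FirstStep:Result}
In the derived category of $R$, we have
\begin{equation*}
C^{nk-*}(B_k(M);R(m))\simeq
\begin{cases}
\bigl(S(V)\Lot_{S(Y)}R\bigr)_k, & \text{if $n+m$ is even},\\
S(V[1])_k[-k], & \text{if $n+m$ is odd}.
\end{cases}
\end{equation*}
\end{mainlemm}

\subsection{Homotopy invariance of derived quotients}
Let $A$ be a torsion free simplicial commutative $R$-algebra.
A chain map $f:C\rightarrow NA$ amounts to an algebra map $\Sym(KC)\rightarrow A$,
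and hence makes $NA$ an $S(C)$-algebra.

\begin{lemm}\label{FirstStep:Homotopy}
Let $D\rightarrow S(C)$ be a map of torsion free augmented dg-algebras.
Up to quasi-isomorphism, $NA\Lot_D R$ depends only on the chain homotopy class of~$f$.
\end{lemm}

\begin{proof}
By (D), a homotopy between $f_0$ and $f_1$ gives a map $KC\rightarrow A^{\Delta^1}$
to the path object, formed weight by weight.
This path object is again a torsion free simplicial commutative algebra.
The two evaluations $N(A^{\Delta^1})\rightarrow NA$ are quasi-isomorphisms of $D$-modules,
for the structures defined by $f_0$ and $f_1$ respectively.
\end{proof}

\subsection{The simplicial presentation}

\subsubsection{Poincar\'e duality}
Let $\tilde{M}$ be the orientation cover of $M$.
The pair $(\bar{M},\partial\bar{M})$ has the homotopy type of a finite simplicial pair.
Hence the one-point compactification of $\tilde{M}$ is equivariantly pointed homotopy equivalent
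to a finite pointed simplicial set $\tilde{X}$ with an involution which is free away from the base point.
Let $X$ be the quotient of $\tilde{X}$.

Let $F_k(\tilde{X})$ be the quotient of $\tilde{X}^{\wedge k}$
by the tuples which have two entries in the same orbit.
The group $G=\{\pm 1\}\wr\Sigma_k$ acts on it, freely away from the base point.
This construction preserves equivariant pointed homotopy equivalences.
Applied to the compactification of $\tilde{M}$,
it gives the one-point compactification of an oriented $G$-cover of $B_k(M)$.
The group $G$ acts on the orientation by $\chi\cdot\sgn^n$,
where $\chi$ is the product of the $k$ signs.

The compactly supported cochains of this cover are the reduced \v{C}ech cochains of its compactification.
As a complex of $G$-modules, they can thus be computed from $F_k(\tilde{X})$.
Poincar\'e duality now gives
\begin{equation}\label{eqn:Duality}
C^{nk-*}(B_k(M);R(m))\simeq
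N\bigl(\tilde{R}[F_k(\tilde{X})]\otimes_G(\chi\cdot\sgn^{n+m})\bigr),
\end{equation}
where $\tilde{R}[-]$ is the reduced free module.

\subsubsection{One generator and one relation}
Let $L=\tilde{R}[\tilde{X}]\otimes_{\{\pm 1\}}\sgn$.
In each simplicial degree, $L$ has one basis element $e_x$, defined up to sign,
for each simplex $x$ of $X$ other than the base point.
We have $NL\simeq V$ and $N\tilde{R}[X]\simeq Y$.

If $n+m$ is odd, the simplicial module in~(\ref{eqn:Duality}) is $\Lambda^k(L)$.
This case of Lemma~\ref{FirstStep:Result} follows from (D) and (I).

If $n+m$ is even, the module in~(\ref{eqn:Duality})
is the quotient of $\Sym^k(L)$ by the monomials with a repeated factor.
The formula $x\mapsto e_x\otimes e_x$ defines a simplicial map $\delta:\tilde{R}[X]\rightarrow L\otimes L$,
and hence an algebra map $\Sym(\tilde{R}[X])\rightarrow\Sym(L)$.
In each degree, the target is a free module on the square-free monomials.
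By (Q), the sum over $k$ of the complexes~(\ref{eqn:Duality}) is
\begin{equation*}
N\Sym(L)\Lot_{N\Sym(\tilde{R}[X])}R.
\end{equation*}
This is the chain level form of the presentation of~\cite{RW}.

By (D), we may replace $L$ by $KV$ and $\tilde{R}[X]$ by $KY$.
The composite of $N\delta$ with the Alexander--Whitney map represents $\Delta$,
and the shuffle map is homotopy inverse to the Alexander--Whitney map.
The resulting structure map $Y\rightarrow S(V)$ is therefore homotopic to $q$.
Lemma~\ref{FirstStep:Homotopy} completes the proof of Lemma~\ref{FirstStep:Result}.\qed

\section{Interlude: Cartan's constructions with weights}\label{Interlude}

The results of this section are essentially those of Cartan~\cite{Cartan},
and the resolution which we use is of the kind studied by Tate~\cite{Tate}.
We include proofs, because we need the weights and the precise integral form of the statements.

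\subsection{The acyclic extension}

\begin{prop}\label{Interlude:Resolution}
Let $C$ be a minimal complex in positive weights.
\begin{enumerate}
\item
For every $f:C\rightarrow A$ as in~\S\ref{Prologue:Killing},
we have $A\Lot_{\Gamma(C)}R\simeq A\langle C;f\rangle$.
\item
There is an isomorphism of dg-algebras $R\langle C;0\rangle\cong\Gamma(C[1]\oplus C^{\sharp})$
which is the identity on $C[1]$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $E(C)=\Gamma(C)\langle C;\iota\rangle$, where $\iota$ is the inclusion.
This is a semi-free $\Gamma(C)$-module, and $A\langle C;f\rangle=A\otimes_{\Gamma(C)}E(C)$.
For (1), it suffices to show that $E(C)\rightarrow R$ is a quasi-isomorphism.

The elements $\sigma c$ and $c'=c-\sigma dc$ form a basis of $C\oplus\sigma C$.
So $E(C)$ is a tensor product of one dg-algebra for each $c$.
If $|c|=0$, this factor is the Koszul complex of $R[c']$.
If $|c|$ is odd, it is spanned by $1$ and the pairs $\gamma_r(\sigma c)\mapsto c'\gamma_{r-1}(\sigma c)$.
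In both cases its homology is $R$.
If $|c|$ is positive and even, put $g_i=\gamma_{p^i}(c')$.
Modulo $p$, the factor becomes
\begin{equation*}
\bigotimes_{i\geq 0}\bigl(\FF_p[g_i]/(g_i^p)\otimes\Lambda(u_{c,i})\otimes\Gamma(v_{c,i+1})\bigr),
\qquad du_{c,i}=g_i,\quad dv_{c,i+1}=g_i^{p-1}u_{c,i}.
\end{equation*}
The $i$th term is the periodic resolution of $\FF_p$ over $\FF_p[g_i]/(g_i^p)$.
We conclude by Nakayama's lemma.

In $R\langle C;0\rangle$, the element $c'=-\sigma dc$ is divisible by $p$,
and hence so is $dv_{c,i}$.
The cycle $dv_{c,i}/p$ is a unit multiple of $u_{c,i}$
plus an expression in generators of smaller weight.
We can use it as a free generator instead of $u_{c,i}$, which proves~(2).
\end{proof}

\subsection{Models of free simplicial algebras}

\begin{fact}\label{Interlude:Divided}
If $A$ is a torsion free simplicial commutative algebra, then $NA$ is divided.
\end{fact}

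Indeed, $z^r$ is a sum indexed by shuffles.
When $z$ has positive even degree,
the group $\Sigma_r$ permutes these shuffles freely without changing the terms.

\begin{prop}\label{Interlude:Cartan}
Let $C$ be a bounded minimal complex concentrated in one positive weight.
The inclusion $C\subset S(C)$ extends to a quasi-isomorphism of dg-algebras
\begin{equation*}
\Gamma(C\oplus C^+)\xrightarrow{\sim}S(C).
\end{equation*}
\end{prop}

\begin{proof}
The statement is clear for $C=R[0]$,
and it is stable under direct sums by the Eilenberg--Zilber theorem.

We show that it passes from $C$ to $C[1]$.
Put $W=C\oplus C^+$, and let $C\oplus\sigma C$ be the cone of $C$.
The algebra $S(C\oplus\sigma C)$ is divided, and it is acyclic in positive weights by (D).
We order the new generators of $E(W)$ by weight and then by degree,
so that the differential of each one involves only earlier ones.
We can then extend the given map $\Gamma(W)\rightarrow S(C)$, one generator at a time, to a map
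\begin{equation*}
E(W)\rightarrow S(C\oplus\sigma C)
\end{equation*}
which is the identity on $\sigma C$.
It is a quasi-isomorphism, since both sides have homology $R$.
Now $\Sym K(C\oplus\sigma C)$ is degreewise free over $\Sym KC$, with quotient $\Sym K(C[1])$.
By (Q) and Proposition~\ref{Interlude:Resolution}, the induced map of quotients
\begin{equation*}
\Gamma(W[1]\oplus W^{\sharp})\cong R\langle W;0\rangle\rightarrow S(C[1])
\end{equation*}
is a quasi-isomorphism.
By~(\ref{eqn:Recursion}), we have $W[1]\oplus W^{\sharp}\cong C[1]\oplus(C[1])^+$, as required.

Next, let $C$ be the complex $R\xrightarrow{p^a}R$ in degrees $1$ and $0$, with $a\geq 1$.
Modulo $p$, the map $\Gamma(C)\rightarrow S(C)$ agrees with the map attached to $R[0]\oplus R[1]$.
It is therefore a quasi-isomorphism.
Every bounded minimal complex is a sum of suspensions of such complexes and of $R[0]$,
so the proof is complete.
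\end{proof}

\section{Second step: operations on sums of products}\label{SecondStep}

In this section $p$ is odd, and all simplicial modules and algebras are defined over~$\FF_p$.
Let $\HH_d=\pi_*\Sym K(\FF_p[d])$, with the generator $x$ in weight $1$.
Let $I_d\subset\HH_d$ be the span of the homogeneous classes $\theta$ such that $|\theta|<d\cdot\wt(\theta)$.
By (D), a class $z\in\pi_d(A)$ of a simplicial commutative algebra
determines an algebra map $z_*:\HH_d\rightarrow\pi_*(A)$.

We call a product $ab$ in $\pi_*(A)$ \emph{admissible}
if both factors have positive degree, or if one factor has degree $0$ and square zero.
Our aim is:

\begin{mainlemm}\label{SecondStep:Result}
If $z\in\pi_d(A)$ is a sum of admissible products, then $z_*(I_d)=0$.
\end{mainlemm}

This statement is an odd primary relative of the product formula for homotopy operations in~\cite{Dwyer}.
It does not extend to all classes of large weight,
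since the divided powers of a sum of products need not vanish.

\subsection{A single product}
Let $C_p$ be the cyclic group of order $p$, acting on $p$-fold smash powers by permutation.

\begin{lemm}\label{SecondStep:Lens}
For $a,b\geq 1$, the natural map
\begin{equation*}
(S^a\wedge S^b)^{\wedge p}/C_p\rightarrow(S^a)^{\wedge p}/C_p\wedge(S^b)^{\wedge p}/C_p
\end{equation*}
is zero in reduced homology with coefficients in $\FF_p$.
\end{lemm}

\begin{proof}
Let $S_a$ be the unit sphere in the sum of $a$ copies of the reduced regular representation of $C_p$,
and let $L_a=S_a/C_p$ be the corresponding lens space.
Our map is an $(a+b+1)$-fold suspension of the map of joins
\begin{equation*}
g:(S_a*S_b)/C_p\rightarrow L_a*L_b.
\end{equation*}
We cover each join by its two halves.
The reduced cohomology of $L_a*L_b$ is spanned by the Mayer--Vietoris coboundaries
of classes $\alpha\times\beta\in H^*(L_a\times L_b)$.
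The classes $\alpha$ and $\beta$ come from $H^*(BC_p)$, which surjects onto the cohomology of lens spaces.
The two projections of $(S_a\times S_b)/C_p$ induce the same $C_p$-cover,
and this cover extends over $(S_a*S_b)/C_p$.
So the pullback of $\alpha\times\beta$ extends over $(S_a*S_b)/C_p$ as well,
and its coboundary vanishes.
Hence $g^*=0$ in reduced cohomology.
\end{proof}

\begin{prop}\label{SecondStep:Product}
If $z$ is an admissible product, then $z_*$ vanishes in all weights $k\geq p$.
\end{prop}

\begin{proof}
If $z=tb$ with $|t|=0$ and $t^2=0$,
then $z_*(\theta)=t^k b_*(\theta)=0$ for $\theta$ of weight $k\geq 2$.

Suppose now that the two factors have degrees $a,b\geq 1$.
We represent them by maps on $\tilde{\FF}_p[S^a]$ and $\tilde{\FF}_p[S^b]$.
Then $z$ is represented by a map on $Q=\tilde{\FF}_p[S^a\wedge S^b]$.
The composite
\begin{equation*}
(Q^{\otimes p})_{C_p}\rightarrow\Sym^p(Q)\rightarrow A
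\end{equation*}
factors through the linearization of the map of Lemma~\ref{SecondStep:Lens},
because $A$ is commutative.
Its first arrow is split surjective, since $C_p$ has index prime to $p$ in $\Sigma_p$.
So $\Sym^p(Q)\rightarrow A$ is zero on homotopy groups.
As we work over a field, it is null-homotopic.

Write $k=pl+r$ with $l\geq 1$ and $0\leq r<p$.
By (D), the composite
\begin{equation*}
\Sym^r(Q)\otimes\Sym^l(\Sym^p(Q))\rightarrow\Sym^k(Q)\rightarrow A
\end{equation*}
is null-homotopic.
Its first arrow is again split surjective,
since $\Sigma_r\times(\Sigma_p\wr\Sigma_l)$ has index prime to $p$ in $\Sigma_k$.
\end{proof}

\subsection{Sums of products}

\begin{obsv}\label{SecondStep:Degrees}
We have $\HH_d=\Gamma(R[d])/p\oplus I_d$.
The classes of the first summand satisfy $|\theta|=d\cdot\wt(\theta)$,
and $I_d$ is concentrated in weights at least $p$.
\end{obsv}

\begin{proof}
Proposition~\ref{Interlude:Cartan} gives $\HH_d=\Gamma(R[d]\oplus T_d)/p$.
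The generators of $T_d$ have weight at least $p$.
It remains to check that they satisfy $|c|<d\cdot\wt(c)$, which we do by induction on $d$.
The inequality clearly passes from $T_d$ to the summand $T_d[1]$ of $T_{d+1}$.
A generator $c$ of $R[d]\oplus T_d$ of weight $w$ contributes generators of weight $p^iw$
and of degree at most $dp^iw+2$.
This is less than $(d+1)p^iw$, because $p\geq 3$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{SecondStep:Result}}
Let $z=z_1+\dots+z_r$ be a sum of admissible products.
Then $z_*$ is the composite
\begin{equation*}
\HH_d\rightarrow\HH_d^{\otimes r}\xrightarrow{(z_1)_*\cdots(z_r)_*}\pi_*(A),
\end{equation*}
where the first map is induced by the diagonal of $\FF_p[d]$.
This map preserves degree and total weight.
By Observation~\ref{SecondStep:Degrees},
it sends a class of $I_d$ to a sum of tensors each of which has a factor in $I_d$.
That factor has weight at least $p$, and Proposition~\ref{SecondStep:Product} applies.\qed

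\section{Final step: splitting off the higher generators}\label{FinalStep}

We return to an arbitrary prime $p$.
The odd case of Theorem~\ref{Thm:Model} follows from Lemma~\ref{FirstStep:Result}
and Proposition~\ref{Interlude:Cartan}.
The even case follows from Lemma~\ref{FirstStep:Result} and from:

\begin{mainlemm}\label{FinalStep:Result}
We have $S(V)\Lot_{S(Y)}R\simeq\Gamma(V)\langle Y;q\rangle\otimes\Gamma(U)$.
\end{mainlemm}

We use the notation of~\S\ref{Prologue:Point}.
Note that $(Y')^+=Y^+$,
and that $\bar{S}(V)=NA$ for a torsion free simplicial commutative algebra $A$,
namely $\Sym(KV)$ or $\Sym(KV)/(t^2)$.
Let $q_*:S(Y')\rightarrow NA$ be the algebra map induced by $q$.

\subsection{The choice of generators}

\begin{prop}\label{FinalStep:Generators}
The quasi-isomorphism $\phi:\Gamma(Y'\oplus Y^+)\rightarrow S(Y')$ of Proposition~\ref{Interlude:Cartan}
can be chosen so that the restriction of $q_*\phi$ to $Y^+$ is null-homotopic.
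\end{prop}

\begin{proof}
The complex $Y^+$ is a sum of Moore complexes, with generators $(u,v)$.
Put $f=q_*\phi$.
It suffices to arrange that each $f(v)$ is a boundary modulo $p$.
Indeed, if $f(v)=d\alpha+p\beta$, then $f(u)=d\beta$ since $NA$ is torsion free,
and $u\mapsto\beta$, $v\mapsto\alpha$ is a null-homotopy.

Suppose that $p=2$.
Modulo $2$, the map $\Delta$ is the coproduct of $H^{BM}_*(M;\FF_2)$, which is cocommutative.
So $q(y)$ is congruent modulo $2$ to a sum of squares of basis elements of $V$.
Such a square is $t^2$, or zero, or of the form $2\gamma_2(x)$.
Hence $q:Y'\rightarrow NA$ vanishes modulo $2$, and so does $q_*$ in positive weights.
Any choice of $\phi$ works.

Suppose that $p$ is odd.
Let $(y_j)$ be a basis of $Y'$.
As $Y'$ is minimal, we have
\begin{equation*}
H_*(S(Y')/p)=\bigotimes_j\HH_{|y_j|}=\Gamma(Y')/p\oplus I,
\end{equation*}
where $I$ is spanned by the tensors with a factor in some $I_{|y_j|}$.
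Each $q(y_j)$ is a sum of admissible products in $\pi_*(A/p)$,
because $t^2=0$ in $A$ when $t$ is present.
By Lemma~\ref{SecondStep:Result}, we have $q_*(I)=0$.

For each pair $(u,v)$, we choose $g\in\Gamma(Y')$, of the same degree and weight as $v$,
such that the class of $\phi(v-g)$ modulo $p$ lies in $I$.
The differential of $\Gamma(Y')$ is divisible by $p$.
The substitutions
\begin{equation*}
v\mapsto v-g,\qquad u\mapsto u-dg/p
\end{equation*}
thus define an automorphism of the dg-algebra $\Gamma(Y'\oplus Y^+)$ which fixes $Y'$.
The composite of $\phi$ with this automorphism has the required property.
\end{proof}

\subsection{Conclusion of the splitting argument}
When $V_0\not=0$, we have $S(Y)=R[y_0]\otimes S(Y')$,
and $t^2$ is a zero divisor neither in $S(V)$ nor in $\Gamma(V\oplus V^+)$.
In all cases, we therefore have
\begin{equation*}
S(V)\Lot_{S(Y)}R\simeq NA\Lot_{S(Y')}R\simeq NA\Lot_{\Gamma(Y'\oplus Y^+)}R,
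\end{equation*}
and Proposition~\ref{Interlude:Cartan} gives a quasi-isomorphism
$\bar{\Gamma}(V)\otimes\Gamma(V^+)\xrightarrow{\sim}NA$.

The structure map $\Gamma(Y'\oplus Y^+)\rightarrow NA$
is the unique extension of its restriction $f$ to $Y'\oplus Y^+$.
In particular, it factors through the map $S(Y'\oplus Y^+)\rightarrow NA$ defined by~$f$.
By Proposition~\ref{FinalStep:Generators} and Lemma~\ref{FirstStep:Homotopy},
we may replace $f$ by the map $(q,0)$.
The new structure map factors as
\begin{equation*}
\Gamma(Y')\otimes\Gamma(Y^+)\rightarrow\Gamma(Y')\xrightarrow{q}\bar{\Gamma}(V)
\rightarrow\bar{\Gamma}(V)\otimes\Gamma(V^+)\xrightarrow{\sim}NA.
\end{equation*}
We obtain
\begin{equation*}
S(V)\Lot_{S(Y)}R\simeq
\bigl(\bar{\Gamma}(V)\Lot_{\Gamma(Y')}R\bigr)\otimes\Gamma(V^+)\otimes\bigl(R\Lot_{\Gamma(Y^+)}R\bigr).
\end{equation*}
By Proposition~\ref{Interlude:Resolution} and~(\ref{eqn:Point}),
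the first factor is $\Gamma(V)\langle Y;q\rangle$
and the last one is $\Gamma(Y^+[1]\oplus(Y^+)^{\sharp})$.
This proves Lemma~\ref{FinalStep:Result}, and Theorem~\ref{Thm:Model} with it.\qed

\section*{Epilogue}

\subsection*{Surface braid groups}
For a surface we have $U=0$, since $T_d=0$ for $d\leq 2$.
For the closed orientable surface of genus $g$, the model reads
\begin{equation*}
R[t]/(t^2)\otimes\Lambda(a_l,b_l,u_0,u_1,\dots)\otimes\Gamma(x,\alpha_l,\beta_l,v_1,v_2,\dots),
\qquad 1\leq l\leq g.
\end{equation*}
Putting $\omega=2(tx+\sum_l a_lb_l)$, its differential is
\begin{equation*}
d\alpha_l=2ta_l,\quad d\beta_l=2tb_l,\quad du_i=\gamma_{p^i}(\omega),\quad
dv_i=\gamma_{p^{i-1}}(\omega)^{p-1}u_{i-1}-\nu_iu_i.
\end{equation*}
The generators have the following weights $k$ and cohomological degrees $j$:
\begin{equation*}
\begin{array}{c|cccccc}
 & x & a_l,b_l & t & \alpha_l,\beta_l & u_i & v_i\\ \hline
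k & 1 & 1 & 1 & 2 & 2p^i & 2p^i\\
j & 0 & 1 & 2 & 2 & 2p^i-1 & 2p^i-2
\end{array}
\end{equation*}
Setting $t=0$ gives the model of the punctured surface.

Two classical computations serve as checks.
For the sphere, the relation $d(u_0\gamma_{k-2}(x))=(2k-2)t\gamma_{k-1}(x)$
gives $H^2(B_k(S^2);\ZZ)=\ZZ/(2k-2)$ for $k\geq 2$.
For six points in the plane,
we find the groups $\ZZ,\ZZ,0,\ZZ/2,\ZZ/2,\ZZ/3$ of Arnold's table~\cite{Arnold}.

For the torus, the model can be solved in closed form.

\begin{mainthm}
For $p\geq 5$, the series $\sum_{j,k}\dim H^j(B_k(S^1\times S^1);\FF_p)\,s^jw^k$ is equal to
\begin{equation*}
\Bigl(1+\frac{w(1+s)^2(1+s^3w^3)}{(1-w)(1-s^2w^2)^2}\Bigr)
\prod_{i\geq 1}\frac{1+s^{2p^i-1}w^{2p^i}}{1-s^{2p^i-2}w^{2p^i}}.
\end{equation*}
\end{mainthm}

\begin{proof}
We have $\omega^3=0$ over $R$.
Modulo $p$, the generators $u_i$ and $v_i$ with $i\geq 1$ are therefore cycles,
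and they contribute the infinite product.
Let $Q$ be the remaining tensor factor, and put $G=\Gamma(x,\alpha,\beta)/p$.
The complexes $Q/tQ$ and $tQ$ both have homology $G\{1,a,b,au_0,bu_0,abu_0\}$,
the second one shifted by $t$.

Let $\kappa$ be the derivation with $\kappa\alpha=a$ and $\kappa\beta=b$.
It gives an exact sequence
\begin{equation*}
0\rightarrow\Gamma(x)/p\rightarrow G\xrightarrow{\kappa}G\{a,b\}\xrightarrow{\kappa}G\{ab\}\rightarrow 0.
\end{equation*}
Up to the factor $2t$, the connecting map $H_*(Q/tQ)\rightarrow H_{*-1}(tQ)$
sends $f\in G$ to $\kappa f$,
and it sends $\xi u_0$ to $(\kappa\xi)u_0\pm x\xi$ for $\xi\in G\{a,b\}$.
It vanishes on $G\{a,b,abu_0\}$.
By exactness, its image is an extension of $G\{abu_0\}$ by $\kappa G$.

Let $h=1/((1-w)(1-s^2w^2)^2)$ be the Poincar\'e series of $G$.
The series of the image is $s\bigl(h-1/(1-w)+s^4w^5h\bigr)$.
So the series of $H_*(Q)$ is
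\begin{equation*}
(1+s^2w)(1+2sw+2s^2w^3+s^3w^4)h-(1+s)\Bigl(h-\frac{1}{1-w}+s^4w^5h\Bigr),
\end{equation*}
which simplifies to the first factor of the statement.
\end{proof}

\subsection*{Maps to spheres}
Suppose that $M$ is smooth and that $m\geq 1$.
Consider the space of compactly supported sections
of the fibrewise one-point compactification of $TM\oplus\RR^m$.
It splits stably as the wedge of the Thom spaces
of $m$ copies of the permutation bundle over the spaces $B_k(M)$~\cite{Boedigheimer}.
Its $j$th cohomology group is thus $\bigoplus_k H^{j-mk}(B_k(M);R(m))$,
which Theorem~\ref{Thm:Model} computes.
For parallelizable $M$, this section space is the space of compactly supported maps from $M$ to $S^{n+m}$.
Taking for $M$ a torus,
we obtain the integral homology of the $n$-fold free loop space
of every sphere of dimension greater than $n$.

\section*{Glossary of notation}

\begin{trivlist}
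\item $A\langle C;f\rangle$: the extension of $A$ which kills $f$ (\S\ref{Prologue:Killing})
\item $C^{\sharp}$, $C^+$, $T_d$, $U$: sums of Moore complexes $P(e,w)$
\item $\Gamma(C)$: the free divided algebra on $C$
\item $\HH_d$, $I_d$: the operations on a class of degree $d$, and those of non-maximal degree (\S\ref{SecondStep})
\item $q$: the diagonal of $M$ followed by the multiplication
\item $R$, $R(m)$: the ring $\ZZ_{(p)}$, and its twist by the $m$th power of the sign
\item $S(C)$: the normalized chains of the free simplicial commutative algebra on $C$
\item $V$, $Y$: minimal models of the twisted and untwisted Borel--Moore chains of $M$
\end{trivlist}

\end{document}
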